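\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{question}[theorem]{Question}

\newcommand{\sg}{\mathfrak{S}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{The largest quantum speedup allowed by a class of permutation groups
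is determined by its block structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cG$ be a class of finite permutation groups, and consider the partial
functions that are invariant when a group of $\cG$ permutes the positions of
their input. Enough symmetry forces the randomized and quantum query
complexities $\R$ and $\Q$ to be polynomially related. In 2020, Ben-David and
Podder asked for a combinatorial characterization of the classes with this
property, and for a measure governing the exponent. The characterization was
known for primitive groups.

We answer both questions for arbitrary classes. The block systems of the
groups define a \textbf{dimension} $d$. If $d$ is finite, then
$\R=O(\Q^{2d})$, and the exponent $2d$ is optimal. Otherwise there are
exponential speedups, already over a binary alphabet. The first case occurs
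exactly when the number of orbits on $k$-subsets is at most $(2k)^{O(k)}$,
uniformly over the class.

The proof adapts the synchronizations, towers and relative Reynolds operators
used by Falque and Thi\'ery for groups with polynomial profile.
\end{abstract}

\section{Introduction}

A basic problem in quantum computing is to decide which tasks admit a large
speedup. In the query model, the input is a word $x\colon E\to\Sigma$, with $E$
and $\Sigma$ finite, and one must evaluate a partial function $f$ with values
in $\{0,1\}$ by looking at few letters of $x$. Write $\R(f)$ and $\Q(f)$ for the
number of queries needed by randomized and quantum algorithms with error at
most $1/3$. These numbers are polynomially related when $f$ is
total~\cite{BBCMW}, but they may be exponentially far apart in general.

Symmetry is a second obstruction to large speedups. Let $G$ be a permutation
group on $E$. The function $f$ is \textbf{$G$-invariant} if its domain and its
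values are preserved by $x\mapsto x\circ g$ for all $g\in G$. For a class $\cG$
of finite permutation groups, $f$ is \textbf{$\cG$-invariant} if it is
$G$-invariant for some $G\in\cG$. Following Aaronson and Ambainis~\cite{AA},
Chailloux~\cite{Chailloux} proved that $\R(f)=O(\Q(f)^3)$ for the class of
symmetric groups. Ben-David and Podder obtained the exponent $6$ for graph
properties, and raised the general problem.

\begin{question}[Ben-David and Podder {\cite[Open Problem 1]{BP}}]
\label{question}
Can the classes of permutation groups that allow superpolynomial quantum
speedups be characterized combinatorially? Is there a combinatorial measure $M$
of the symmetry such that all invariant functions satisfy
$\R(f)=\Q(f)^{O(M)}$, while some satisfy $\R(f)=\Q(f)^{\Omega(M)}$?
\end{question}

The closest earlier result is due to Ben-David, Childs, Gily\'en, Kretschmer,
Podder and Wang~\cite{BCGKPW}. They settled the first question for
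\emph{primitive} groups. For general groups they found a necessary condition
for the absence of superpolynomial speedups: there must be boundedly many
primitive components, all of them close to hypergraph symmetries. The
difficulty with the converse is that a group is only a \emph{subgroup} of the
wreath product of its components, and a subgroup has more invariant functions.
The actions on different blocks may be tied to each other, and the extensions
involved need not split.

In this paper we prove the converse and determine the exponent exactly. The
measure is the \textbf{dimension} of the class
(Definition~\ref{def.dimension}). Informally, it counts the choices among
unboundedly many interchangeable objects that are needed to specify a point of
$E$. Recall that the \textbf{profile} $\varphi_G(k)$ is the number of orbits of
$G$ on the $k$-subsets of $E$.

\begin{theorem}[Main Theorem]
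\label{main}
Let $\cG$ be a class of finite permutation groups, of dimension $d$.
\begin{enumerate}
\item If $d$ is finite, every nonconstant $\cG$-invariant function, over any
alphabet, satisfies
\[
\R(f)=O\bigl(\Q(f)^{2d}\bigr),
\]
with a constant depending only on $\cG$. For $d\geq1$, this fails for every
exponent smaller than $2d$.
\item If $d$ is infinite, there are $\cG$-invariant functions over the alphabet
$\{0,1\}$ with $\R(f)$ arbitrarily large and $\Q(f)\leq(\log\R(f))^{O(1)}$.
\item The dimension is finite if and only if there is a constant $c$ such that
$\varphi_G(k)\leq(2k)^{ck}$ for all $G\in\cG$ and $k\geq1$.
\end{enumerate}
\end{theorem}

\begin{corollary}
A class allows no superpolynomial quantum speedup if and only if its profiles
are uniformly bounded by $(2k)^{O(k)}$. Its optimal exponent is then an even
integer. Every other class allows exponential speedups.
\end{corollary}

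We treat Question~\ref{question} for classes, since the complexities are
bounded for any single group. The functions showing that $2d$ is optimal use
growing alphabets, and we do not determine the best exponent for a fixed
alphabet. The classification of finite simple groups enters through
Theorem~\ref{maroti} only.

The particular families above have been studied for their own sake. Aaronson
and Ambainis conjectured the exponent $2$ for fully symmetric functions.
Optimal separations under full permutation symmetry and under graph symmetry
are the subject of a recent preprint of Huang, Li, Ye and Zheng~\cite{HLYZ}.
Our theorem gives the exponents $2$ and $4$ for these two families, and we
claim no priority for them. Our contribution is the result for all classes.

The group theory follows the strategy of Falque and Thi\'ery~\cite{FT} for
infinite groups with polynomial profile. They decompose the group along its
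blocks and control the \emph{synchronizations} between the pieces. They show by
a conjugation argument that a \emph{tower} of stabilizers is constant, and they
average over cosets with a \emph{relative Reynolds operator}.
Lemmas~\ref{synchro}, \ref{tower} and~\ref{angles} are our counterparts of
these steps. Describing a structure by a tree of coordinates is an idea from
model theory; see~\cite{CH}.

The quantum part also has precedents. Recording the positions on which a state
depends is Zhandry's compressed oracle method~\cite{Zhandry}. Versions for
random permutations are due, among others, to Rosmanis~\cite{Rosmanis} and to
Carolan and Majenz~\cite{CM}, whose analysis holds up to the square root of the
degree. A recording oracle for arbitrary groups appears in~\cite{FLMNW}.
Trading $T$ quantum queries for a pool of $O(T^2)$ samples is known for
reflections and state preparation oracles~\cite{JLS,TWZ}. We use these ideas,
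but prove all the estimates that we need.

Section~\ref{sec.prelim} defines the dimension and attaches a tree of
coordinates to each group of a class of finite dimension.
Section~\ref{sec.towers} studies synchronizations and towers in such a tree,
and singles out a small set of leaves, the \emph{window}.
Section~\ref{sec.simulation} shows that all the queries of a quantum algorithm
can be moved into the window. Section~\ref{sec.infinite} treats classes of
infinite dimension, and Section~\ref{sec.proof} assembles the proof of the Main
Theorem.

\section{Preliminaries}
\label{sec.prelim}

Groups act on the left, $G_v$ is the stabilizer of $v$, and logarithms are in
base $2$. We write $S+a$ and $S-a$ for adding and removing a point.

\subsection{Query algorithms}

A quantum algorithm $A$ that \textbf{reads only} a set $\Omega$ of positions
works in a finite dimensional Hilbert space $\cA=\CC^\Omega\otimes\cA_0$. It
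alternates fixed unitaries with queries $\sum_u\proj{u}\otimes U(x(u))$, where
the unitary $U(\sigma)$ adds the letter $\sigma$ to an answer register. It ends
with a projective measurement, and $A(x)$ denotes its acceptance probability.

We use Grover search in the following form~\cite{BHMT}: if a proportion at
least $1/s$ of a set is marked, a marked element can be found with bounded
error using $O(\sqrt s)$ tests. We also need the following separation.

\begin{theorem}[Bansal and Sinha~\cite{BS}; Sherstov, Storozhenko and
Wu~\cite{SSW}]
\label{forrelation}
For each $\delta>0$, there are partial functions $F_N$ on $\{0,1\}^N$ with
$\Q(F_N)=O_\delta(1)$ and $\R(F_N)=\Omega_\delta(N^{1-\delta})$.
\end{theorem}

\subsection{Block systems, primitive groups and dimension}

A \textbf{chain} of $G$, of \textbf{length} $\ell$, is a maximal chain of
blocks $B_0\supsetneq\dots\supsetneq B_\ell$, where $B_0$ is an orbit and
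$B_\ell$ is a singleton. Its $i$-th \textbf{component} is the primitive group
induced by the stabilizer of $B_{i-1}$ on the translates of $B_i$ contained in
$B_{i-1}$.

Take $t$ \textbf{rows} of $m\geq5$ \textbf{symbols} each, and let
$1\leq p\leq m/2$. A \textbf{Cameron group} is a primitive group $P$ with
$\Alt(m)^t\leq P\leq\sg_m\wr\sg_t$, acting on the $\binom mp^t$ sets that
contain exactly $p$ symbols of each row. Its \textbf{weight} is $pt$. Every
other primitive group has weight $\infty$.

\begin{theorem}[Cameron~\cite{Cameron}; Mar\'oti~\cite{Maroti}]
\label{maroti}
A primitive group $P$ of degree $n$ which is not a Cameron group satisfies
$\log|P|=O(\log^2n)$.
\end{theorem}

\begin{definition}
\label{def.dimension}
If the numbers of orbits or the lengths of the chains of the groups in $\cG$
are unbounded, the \textbf{dimension} of $\cG$ is $\infty$. Otherwise, let
$d_n$ be the supremum, over all chains of all groups in $\cG$, of the total
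weight of the components of degree larger than $n$. The \textbf{dimension} is
then the limit of the nonincreasing sequence $(d_n)$.
\end{definition}

\begin{examples}
The symmetric groups form a class of dimension $1$. For fixed $p$, their
actions on $p$-subsets form a class of dimension $p$. For fixed $\ell$, the
imprimitive wreath products of $\ell$ symmetric groups form a class of
dimension $\ell$. The cyclic groups form a class of infinite dimension.
\end{examples}

\subsection{Trees of coordinates}

A group acting on a set $C$ is \textbf{giant} on $C$ if the induced group
contains $\Alt(C)$. When $|C|\geq5$, each of its normal subgroups is then
trivial or giant on $C$. Furthermore, the intersection of two normal subgroups
that are giant on $C$ is giant on $C$, because it contains their commutator.

\begin{definition}
Let $b\geq6$. A \textbf{$(b,d)$-tree} for $G$ is a finite rooted tree of height
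at most $b$ on which $G$ acts, together with an equivariant surjection $\theta$
from its leaves onto $E$, such that the following holds. Call a node
\textbf{wide} if it has more than $b$ children. Then the stabilizer of a wide
node is giant on its children, and each branch contains at most $d$ wide nodes.
\end{definition}

\begin{proposition}
\label{trees}
Let $\cG$ have finite dimension $d$. There is a constant $b$ such that each
$G\in\cG$ has a $(b,d)$-tree in which
\begin{enumerate}
\item the fibers of $\theta$ have size at most $b$;
\item the stabilizer of each node contains the pointwise stabilizer of at most
$b$ points of $E$.
\end{enumerate}
For every $s$, some $G\in\cG$ has such a tree with a branch containing $d$ wide
nodes, each having at least $s$ children.
\end{proposition}

\begin{proof}
Let $\ell_0$ bound the lengths of the chains. Choose $n_0$ such that
$d_{n_0}=d$, and such that every Cameron group of weight at most $d$ and degree
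larger than $n_0$ has $m>(d!)^{\ell_0}$.

Take a chain of $G$, and let $G^{(i)}$ be the stabilizer of $B_i$. We build a
decreasing sequence of subgroups, starting from $G$. Suppose that its current
last term $K$ has index at most $(d!)^{i-1}$ in $G^{(i-1)}$. If the $i$-th
component has degree at most $n_0$, append $K\cap G^{(i)}$. Otherwise this
component is a Cameron group. The image of $K$ in it contains $\Alt(m)^t$,
since $\Alt(m)$ has no proper subgroup of index less than $m$. Append the
subgroup of $K$ that preserves each row. Then fix, one after the other, the
$pt$ symbols that make up $B_i$. Each of these $pt$ steps takes a point
stabilizer in a giant action of degree larger than $m-p$, and the last group
has index at most $(pt)!\leq d!$ in $K\cap G^{(i)}$. In both cases we reach a
subgroup of index at most $(d!)^i$ in $G^{(i)}$.

The left cosets of the successive terms form a tree, whose leaves map onto the
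orbit $B_0$ with fibers of size at most $(d!)^{\ell_0}$. Build one such tree
for each orbit, and join them under a common root. For $b$ large enough, this
is a $(b,d)$-tree satisfying~(1).

Each term of the sequence is an intersection of boundedly many groups, each of
which is some $G^{(i)}$ or the stabilizer in some $G^{(i-1)}$ of a row or of a
symbol. Fixing a point of a block stabilizes the block. Fixing a symbol
stabilizes its row. Each symbol is the set difference of two points of the
Cameron group, so it is fixed as soon as two suitable blocks are. This
proves~(2).

For the last claim, note that $d_n=d$ for all $n\geq n_0$. Hence some chain has
components of degree larger than $n$ whose total weight is $d$. These
components satisfy $m^d>n$. Use this chain, with $n$ large.
\end{proof}

\section{Synchronizations and towers}
\label{sec.towers}

In this section and the next, we fix a group $G$ with a $(b,d)$-tree. We set
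$z=b+2$ and fix an integer $r\geq6z$. Let $G_j$ be the normal subgroup of $G$
that fixes all nodes of depth at most $j$.

\subsection{Axes and supports}

Fix a depth $j$ and put $H=G_j$. Consider those sets of children of nodes of
depth $j$ that have size at least $r$ and on which $H$ is giant. Choose one in
each isomorphism class of $H$-sets. The chosen sets $X_1,X_2,\dots$ are the
\textbf{axes} of depth $j$, and $X$ is their disjoint union. The number of axes
is not bounded in terms of $b$.

For each axis $X_i$ we define sets $\supp_i(v)\subseteq X_i$ by descending the
tree, starting with the empty set at the root. A node $v$ is
\textbf{synchronized} with $X_i$ if there is an $H_v$-equivariant bijection
$\sigma_v$ from its children onto $X_i\setminus\supp_i(v)$. In that case, put
$\supp_i(w)=\supp_i(v)+\sigma_v(w)$ for each child $w$ of $v$. Otherwise, put
$\supp_i(w)=\supp_i(v)$. The \textbf{support} of $v$ is
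$\supp(v)=\bigcup_i\supp_i(v)$. Let $K_v$ be the kernel of the action of $H_v$
on the children of $v$.

\begin{lemma}
\label{synchro}
The group $H_v$ fixes $\supp_i(v)$ pointwise and is giant on
$X_i\setminus\supp_i(v)$. If $v$ is not synchronized with $X_i$, then $K_v$ is
giant on $X_i\setminus\supp_i(v)$ as well.
\end{lemma}

\begin{proof}
The first claim holds at the root. Assume it for $v$, and put
$X'=X_i\setminus\supp_i(v)$, so that $|X'|\geq r-b>z$. If $K_v$ is not giant on
$X'$, then it is trivial on $X'$. The group induced by $H_v$ on $X'$ is then a
quotient of the group $P$ that it induces on the children of $v$. Hence
$|P|>b!$ and $v$ is wide. Since $H_v$ is normal in $G_v$, the group $P$ is
giant, of some degree $n\geq7$. Its proper quotients have order at most $2$, so
the quotient map is an isomorphism. As
$\operatorname{Aut}(\Alt(n))=\sg_n$, this isomorphism is induced by a
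bijection, and $v$ is synchronized. This proves the second claim for $v$.

Now let $w$ be a child of $v$. In the synchronized case, $H_w$ is the
stabilizer of $\sigma_v(w)$ in $H_v$. In the other case,
$K_v\leq H_w\leq H_v$. Either way, the first claim holds for $w$.
\end{proof}

A giant group of degree at least $4$ has trivial centralizer. So $\sigma_v$ is
unique, and $\supp(hv)=h\supp(v)$ for $h\in H$. In particular, $G_{j+1}$ does
not change the supports of depth $j$.

We next lift permutations of $X$ to elements of $H$ that move as little as
possible. For a $z$-subset $Z$ of an axis $X_i$, let $H^Z$ be the group of
elements of $H$ that act on $X_i$ as an even permutation of $Z$. Let
$\Lambda_Z$ be the smallest normal subgroup of $H^Z$ that is giant on $Z$. No
proper normal subgroup of $\Lambda_Z$ is giant on $Z$: the smallest such
subgroup is unique, hence normal in $H^Z$.

\begin{lemma}
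\label{local}
The group $\Lambda_Z$ fixes every node whose support is disjoint from $Z$, and
it fixes $X\setminus Z$ pointwise. Every support has size at most $d$.
\end{lemma}

\begin{proof}
Let $w$ be a child of $v$ with $\supp_i(w)\cap Z=\emptyset$. By induction,
$\Lambda_Z\leq H_v$. If $v$ is synchronized with $X_i$, then $\Lambda_Z$ fixes
$\sigma_v(w)$, and hence $w$. If not, $K'=K_v\cap H^Z$ is giant on $Z$ by
Lemma~\ref{synchro}. The groups $K'$ and $\Lambda_Z$ normalize each other. So
$K'\cap\Lambda_Z$ is a normal subgroup of $\Lambda_Z$ containing
$[K',\Lambda_Z]$, and it is giant on $Z$. Thus $\Lambda_Z\leq K_v$, and
$\Lambda_Z$ fixes $w$.

Let $X_{i'}$ be another axis. Its parent is fixed by $H$, so its support is
empty by Lemma~\ref{synchro}. This parent is not synchronized with $X_i$,
because distinct axes are not isomorphic. So $\supp_i$ is empty on $X_{i'}$,
and $\Lambda_Z$ fixes $X_{i'}$ pointwise.

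Finally, suppose that $v$ is synchronized with $X_i$, and take
$Z\subseteq X_i\setminus\supp_i(v)$. Then $\Lambda_Z$ fixes $v$, moves some of
its children, and is trivial on the other axes. So $v$ is synchronized with no
other axis. Synchronized nodes are wide, whence the bound $d$.
\end{proof}

For $Y\subseteq X$, let $L_Y$ be the group generated by the $\Lambda_Z$ with
$Z\subseteq Y$. It fixes $X\setminus Y$ pointwise, as well as every node whose
support is disjoint from $Y$. On $X$ it induces the product of the groups
$\Alt(Y\cap X_i)$, over the axes with $|Y\cap X_i|\geq z$. Moreover
$hL_Yh^{-1}=L_{hY}$ for $h\in H$.

\subsection{The tower is constant}

The stabilizer $(L_Y)_s$ of a point $s\in Y$ may be larger than its normal
subgroup $L_{Y-s}$. As $Y'$ decreases from $Y$, the images of the groups
$(L_{Y'})_s$ in the quotient form a \textbf{tower}. As in~\cite[Section~4]{FT},
a conjugation argument shows that it is constant.

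\begin{lemma}
\label{tower}
Let $s\in Y'\subseteq Y\subseteq X$, with $s\in X_i$ and $|Y'\cap X_i|\geq3z$.
Then $(L_Y)_s=(L_{Y'})_s\,L_{Y-s}$.
\end{lemma}

\begin{proof}
The right hand side $M$ is a subgroup of the left hand side. Let
$s\in U\subseteq Y\cap X_i$ with $|U|\leq3z$. Some $\beta\in L_{Y-s}$ maps $U$
into $Y'$, so $(L_U)_s=\beta^{-1}(L_{\beta U})_s\,\beta\leq M$.

For each $c\in Y\cap X_i$, choose a $z$-subset $Z_c$ of $Y\cap X_i$ containing
$s$ and $c$, and an element $t_c\in\Lambda_{Z_c}$ with $t_cs=c$; take $t_s=1$.
By Schreier's lemma, $(L_Y)_s$ is generated by the elements
$t_{\gamma c}^{-1}\gamma t_c$ with $\gamma\in\Lambda_Z$ and $Z\subseteq Y$. If
$Z\subseteq X_i$, such an element lies in $(L_U)_s$ for
$U=Z\cup Z_c\cup Z_{\gamma c}$. Otherwise $\gamma c=c$ and $t_c$ normalizes
$\Lambda_Z$, so the element lies in $\Lambda_Z\leq L_{Y-s}$.
\end{proof}

\subsection{The window}

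Choose $r$ points in each axis of each depth, and let $\Delta_j$ be the set of
points chosen at depth $j$. The \textbf{window} $\Omega_r$ is the set of leaves
whose support of depth $j$ is contained in $\Delta_j$ for every $j$.

\begin{proposition}
\label{window}
We have $|\Omega_r|\leq b^br^d$. If $dk\leq r$, then every set of $k$ leaves is
mapped into $\Omega_r$ by some element of $G$.
\end{proposition}

\begin{proof}
Let $v$ be a node whose set $C$ of children has size at least $r$. We claim
that $v$ is synchronized with an axis of some depth. Take the largest $j$ such
that $(G_j)_v$ is giant on $C$, and put $H=G_j$. Consider the kernels of $H_v$
on the sets of children of the nodes of depth $j$. Their intersection
$(G_{j+1})_v$ is not giant on $C$. So one of them, say the kernel $K'$ on the
set $C'$, is trivial on $C$. Then $|C'|!\geq|C|!/2$, whence
$|C'|\geq|C|\geq r$. The group $H$ is nontrivial on $C'$, hence giant on it,
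and $C'$ is isomorphic to an axis $X_i$. If $v$ were not synchronized with
$X_i$, then $K_vK'$ would have index at most $2$ in $H_v$, by
Lemma~\ref{synchro}. This is impossible, since $K_vK'$ is trivial on $C$.

It follows that every node has at most $r$ children leading to $\Omega_r$. A
node that is not wide has at most $b$ children, and the bound follows.

For the second claim, apply an element of $G_0$ that maps the supports of depth
$0$ into $\Delta_0$, then an element of $G_1$ that does the same at depth $1$,
and so on. Each step preserves the supports of smaller depth.
\end{proof}

\section{Moving the queries into the window}
\label{sec.simulation}

Fix $T\geq1$, put $\kappa=d(T+1)+1$, and assume in addition that
$r\geq8\kappa$. We work at a single depth $j$, with $H=G_j$ and
$\Delta=\Delta_j$. Until Corollary~\ref{simulation}, all implied constants are
absolute.

\begin{theorem}[Reduction]
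\label{reduction}
Let $A$ be a $T$-query algorithm that reads only an $H$-stable set $\Omega$ of
leaves. There is a $T$-query algorithm $A'$ that reads only
$\Omega'=\{u\in\Omega\mid\supp(u)\subseteq\Delta\}$ and satisfies, for every
word $x$,
\[
\bigl|\EE_{h\in H}A(x\circ h)-\EE_{h\in H}A'(x\circ h)\bigr|
=O(\kappa/\sqrt r).
\]
\end{theorem}

We shall run $A$ on all the words $x\circ h$ in superposition. Its state splits
into pieces, each depending on few points of $X$, and we translate each piece
into $\Delta$. The point is to update this decomposition at each query with an
error of order $1/\sqrt r$, whatever the number of axes.

\subsection{Reynolds operators and pure vectors}

Let $\cH$ be the space of functions $\psi\colon H\to\cA$, with
$\|\psi\|^2=\EE_h\|\psi(h)\|^2$. The group $H$ acts unitarily on it by
$(\gamma\psi)(h)=\psi(h\gamma)$. For $S\subseteq X$, let $\Pi_S$ be the
\textbf{Reynolds operator} of $L_{X\setminus S}$, that is, the average of its
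elements. It is the orthogonal projection onto the space $V_S$ of vectors fixed
by this group. The spaces $V_S$ increase with $S$, and
$\gamma V_S=V_{\gamma S}$.

From now on, $D$, $S$ and $S'$ denote subsets of $X$ of size at most $\kappa$.
For $D\subseteq S$, a vector $\psi\in V_S$ is \textbf{pure on $S$ over $D$} if
$\Pi_{S-s}\psi=0$ for all $s\in S\setminus D$. Let $P^D_S$ be the orthogonal
projection onto these vectors. They form the kernel of the positive operator
$1-\Pi_S+\sum_{s\in S\setminus D}\Pi_{S-s}$, so $P^D_S$ lies in the algebra
generated by $L_{X\setminus D}$. Put $m_i=|X_i|$.

\begin{lemma}
\label{angles}
Let $\psi$ be pure on $S$ over $D$, and let $S'\supseteq D$. Put
$n_i=|(S\setminus S')\cap X_i|$ and $n'_i=|(S'\setminus S)\cap X_i|$.
\begin{enumerate}
\item If $n'_i<n_i$ for some $i$, then $\Pi_{S'}\psi=0$.
\item If $n'_i=n_i$ for all $i$, then
$\|\Pi_{S'}\psi\|\leq\|\psi\|\prod_in_i!\,(2/m_i)^{n_i}$.
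\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|S\setminus S'|$; the case $S\subseteq S'$ is trivial.
Choose $i$ with $n_i>0$, and with $n_i'<n_i$ in case~(1). Take
$s\in(S\setminus S')\cap X_i$, and put $Y=X\setminus(S-s)$ and
$Y'=Y\setminus S'$. Then $|Y'\cap X_i|\geq m_i-2\kappa\geq m_i/2\geq3z$.

The group $L_{Y-s}$ fixes $\psi$. By Lemma~\ref{tower}, the averages of $\psi$
under $(L_Y)_s$ and under $(L_{Y'})_s$ are therefore the same vector
$\bar\psi$. For $c\in Y\cap X_i$, put $\psi_c=\gamma\bar\psi$, where $\gamma$
is any element of $L_Y$ with $\gamma s=c$. This is an average of translates of
$\psi$ by elements that fix $S-s$ pointwise and send $s$ to $c$. So $\psi_c$ is
pure on $S-s+c$ over $D$, and $\|\psi_c\|\leq\|\psi\|$.

Now average over the cosets of the two stabilizers. We find that
$\Pi_{X\setminus Y}\psi$ is the mean of the $\psi_c$ over $Y\cap X_i$, and that
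$\Pi_{X\setminus Y'}\psi$ is their mean over $Y'\cap X_i$. The first mean
vanishes by purity. As $S'\subseteq X\setminus Y'$, we obtain
\[
\Pi_{S'}\psi=\Pi_{S'}\Pi_{X\setminus Y'}\psi
=-\frac1{|Y'\cap X_i|}\sum_{c\in(S'\setminus S)\cap X_i}\Pi_{S'}\psi_c .
\]
The sum has $n_i'$ terms. Replacing $S$ by $S-s+c$ lowers both $n_i$ and $n_i'$
by one, and both claims follow by induction.
\end{proof}

Let $\cH_0=\sum_{|S|\leq dT}V_S$. This space is stable under $H$.

\begin{lemma}
\label{frame}
Let $\psi\in\cH_0$ and $|D|\leq d$.
\begin{enumerate}
\item We have $P^D_S\psi=0$ when $|S|=\kappa$, and
\[
\|\psi\|^2\leq\sum_{S\supseteq D}\|P^D_S\psi\|^2\leq(1+8\kappa/r)\|\psi\|^2 .
\]
\item Let $|D|<d$ and $a\in X\setminus D$. Summing over the sets $S\supseteq D$
with $a\notin S$ and $|S|<\kappa$,
\[
\sum_S\bigl\|P^D_S\psi+P^D_{S+a}\psi-P^{D+a}_{S+a}\psi\bigr\|^2
=O(1/r)\,\|\psi\|^2 .
\]
\end{enumerate}
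\end{lemma}

\begin{proof}
All the operators involved lie in the algebra generated by
$L=L_{X\setminus D}$. We may thus restrict them to an irreducible $L$-submodule
$W$ of $\cH_0$. Put $W_S=\Pi_SW$. Since $W\subseteq\cH_0$, we have $W_S\neq0$
for some $S\supseteq D$ with $|S|<\kappa$. Take a minimal such set $S_0$. Call
$S\supseteq D$ \textbf{typical} if $|S\cap X_i|=|S_0\cap X_i|$ for all $i$.

The group $L$ is transitive on the typical sets. So $W$ is the sum of the $W_S$
with $S$ typical, and $P^D_S=\Pi_S$ for these sets, by minimality. If $S$ is
not typical, a pure vector on $S$ is orthogonal to every $W_{S'}$ with $S'$
typical: apply Lemma~\ref{angles}(1) to the pair $(S,S')$ or to the pair
$(S',S)$. Therefore
\begin{equation}
\label{atypical}
P^D_S=0\quad\text{and}\quad W_S=\sum_{s\in S\setminus D}W_{S-s}
\qquad\text{when $S$ is not typical.}
\end{equation}

\emph{Proof of (1).} By Schur's lemma, the sum of the $\Pi_S$ over the typical
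sets is a scalar $c$ on $W$. Evaluate it at a unit vector $\xi\in W_{S_0}$, and
put $k_i=|S_0\cap X_i|$. Lemma~\ref{angles}(2) gives
\begin{equation}
\label{product}
1\leq c=\sum_{S\text{ typical}}\|\Pi_S\xi\|^2
\leq\prod_i\sum_{n\geq0}\binom{k_i}n\binom{m_i}n n!^2
\Bigl(\frac2{m_i}\Bigr)^{2n}
\leq\prod_i\Bigl(1-\frac{4k_i}r\Bigr)^{-1}\leq1+\frac{8\kappa}r .
\end{equation}

\emph{Proof of (2).} Suppose first that $S$ is not typical. By
\eqref{atypical}, a vector of $W$ that is pure on $S+a$ over $D+a$ is
orthogonal to $W_S$, so it is pure over $D$. Hence the term of $S$ vanishes.

Suppose now that $S$ is typical. Let $W'$ be the sum of the $W_{S'}$ over the
typical sets $S'$ containing $a$, and let $W''$ be its orthogonal complement in
$W$. Both are stable under $L'=L_{X\setminus(D+a)}$. Write $\psi=\psi'+\psi''$
accordingly. By Lemma~\ref{angles}(1), a vector of $W$ that is pure on $S+a$
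over $D+a$ lies in $W''$. Conversely, let $s\in S\setminus D$. The space
$W_{S+a-s}$ lies in $W'$ if $s$ belongs to the axis of $a$, and it is zero
otherwise, again by Lemma~\ref{angles}(1). Hence
$\xi_S:=P^{D+a}_{S+a}\psi$ equals $\Pi_{S+a}\psi''$, and the vector in the term
of $S$ is
\[
\Pi_S\psi-\xi_S=\Pi_S\psi'-(1-\Pi_S)\xi_S .
\]
We bound the two parts separately. All sums over $S$ below are over typical
sets.

The operator $\sum_{S\not\ni a}\Pi_S=c-\sum_{S\ni a}\Pi_S$ commutes with $L'$
and lies in the algebra that $L'$ generates. So it is a scalar on each
irreducible $L'$-submodule of $W'$. Such a submodule is not orthogonal to all
the $W_{S'}$ with $S'\ni a$ typical, and it is stable under the corresponding
$\Pi_{S'}$. It therefore contains a unit vector $\xi$ of one of these spaces,
and the scalar is $\sum_{S\not\ni a}\|\Pi_S\xi\|^2$. We estimate this sum as in
\eqref{product}. Since $a$ must be one of the removed points, the factor of its
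axis is now at most
\[
\sum_{n\geq1}\binom{\kappa-1}{n-1}n!\Bigl(\frac4r\Bigr)^n
\leq\frac4r\sum_{n\geq1}n\Bigl(\frac{4\kappa}r\Bigr)^{n-1}\leq\frac{16}r .
\]
Thus $\sum_{S\not\ni a}\|\Pi_S\psi'\|^2\leq32\|\psi\|^2/r$.

Next, put $\eta=(1-\Pi_S)\xi_S$. By \eqref{atypical} applied to $S+a$, we can
write $\eta=\sum_s\eta_s$ with $\eta_s\in W_{S+a-s}$, where $s$ runs over the
points of $(S+a)\setminus D$ in the axis of $a$. By Lemma~\ref{angles}(2), the
product of the projections onto two of these spaces has norm at most $2/r$. So
$\|\eta\|^2\geq\frac12\sum_s\|\eta_s\|^2$. The Cauchy--Schwarz inequality,
applied to $\|\eta\|^2=\sum_s\langle\Pi_{S+a-s}\eta,\eta_s\rangle$, now gives
\[
\|\eta\|^2\leq2\sum_s\|\Pi_{S+a-s}\eta\|^2
=2\sum_{s\neq a}\|\Pi_{S+a-s}\Pi_S\xi_S\|^2
\leq\frac{8\kappa}{r^2}\|\xi_S\|^2\leq\frac1r\|\xi_S\|^2 .
\]
Finally $\sum_S\|\xi_S\|^2\leq2\|\psi\|^2$, by~(1) applied to $D+a$.
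\end{proof}

The next lemma tests whether a vector depends on a point, using only elements
that stabilize $\Delta$. For $S\subseteq\Delta$, let $\Theta_S$ be the Reynolds
operator of $L_{\Delta\setminus S}$. It is the identity on $V_S$.

\begin{lemma}
\label{test}
Let $a\notin S$ and $S+a\subseteq\Delta$. If $\xi$ is pure on $S+a$ over $S$,
then $\|\Theta_S\xi\|^2\leq4\|\xi\|^2/r$.
\end{lemma}

\begin{proof}
The left hand side is the mean of $\langle\xi,\gamma\xi\rangle$ over
$\gamma\in L_{\Delta\setminus S}$. A proportion at most $2/r$ of these elements
fix $a$. For the others $\gamma\xi\in V_{S+\gamma a}$, so
$|\langle\xi,\gamma\xi\rangle|\leq2\|\xi\|^2/r$ by Lemma~\ref{angles}(2).
\end{proof}

\subsection{The simulation}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Add to $\cH$ a register with basis $\ket S$, for $|S|\leq\kappa$. Let
$H_\Delta$ be the setwise stabilizer of $\Delta$. Call an operator
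\textbf{admissible} if it has norm at most $1$, does not depend on $x$, and is
a matrix, indexed by the sets $S$, with entries in the algebra generated by
$H_\Delta$. For each $S$, choose $\gamma_S\in L_X$ with
$\gamma_SS\subseteq\Delta$, taking $\gamma_\emptyset=1$. For $|D|\leq d$, put
\[
J_D\psi=\sum_{S\supseteq D}\ket S\otimes\gamma_SP^D_S\psi .
\]

\emph{Step 1: changing $D$.} Let $|D|<d$ and $a\notin D$. We construct an
admissible $C$ such that $CJ_D-J_{D+a}$ and $C^*J_{D+a}-J_D$ have norm
$O(1/\sqrt r)$ on $\cH_0$.

Take $S\supseteq D$ with $a\notin S$ and $|S|<\kappa$. Put
$\gamma=\gamma_{S+a}$ and $\Theta=\Theta_{\gamma S}$. The sets
$\gamma_S^{-1}\Delta$ and $\gamma^{-1}\Delta$ both contain $S$ and meet each
axis in $r$ points. So some $\beta\in L_{X\setminus S}$ maps the first onto the
second. Then $\lambda=\gamma\beta\gamma_S^{-1}$ lies in $H_\Delta$, and
$\lambda\gamma_S=\gamma$ on $V_S$. Define
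\[
C\bigl(\ket S\otimes\xi_0+\ket{S+a}\otimes\xi_1\bigr)
=\ket{S+a}\otimes\bigl(\Theta\lambda\xi_0+(1-\Theta)\xi_1\bigr),
\]
and let $C$ vanish on the labels that belong to none of the disjoint pairs
$\{S,S+a\}$. This operator is admissible.

For $\psi\in\cH_0$, put $\psi_0=P^D_S\psi$, $\psi_1=P^D_{S+a}\psi$ and
$e_S=\Theta\gamma\psi_1$. Then
\begin{align*}
C\bigl(\ket S\otimes\gamma_S\psi_0+\ket{S+a}\otimes\gamma\psi_1\bigr)
&=\ket{S+a}\otimes\bigl(\gamma(\psi_0+\psi_1)-e_S\bigr),\\
C^*\bigl(\ket{S+a}\otimes\gamma(\psi_0+\psi_1)\bigr)
&=\ket S\otimes(\gamma_S\psi_0+\lambda^{-1}e_S)
+\ket{S+a}\otimes(\gamma\psi_1-e_S).
\end{align*}
Lemmas~\ref{test} and~\ref{frame}(1) give
$\sum_S\|e_S\|^2\leq8\|\psi\|^2/r$. By Lemma~\ref{frame}(2), replacing each
$\psi_0+\psi_1$ by $P^{D+a}_{S+a}\psi$ costs $O(\|\psi\|/\sqrt r)$ in total.
This proves both estimates.

By composition we obtain, for each $D$ with $|D|\leq d$, an admissible $C_D$
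such that $C_DJ_\emptyset-J_D$ and $C_D^*J_D-J_\emptyset$ have norm
$O(d/\sqrt r)$ on $\cH_0$.

\emph{Step 2: one query.} Define $(U_u\psi)(h)=U(x(hu))\psi(h)$. Querying all
the words $x\circ h$ at once is the operator
$\mathcal U=\sum_u\proj u\otimes U_u$. We have
$\gamma U_u\gamma^{-1}=U_{\gamma u}$. By Lemma~\ref{local}, $U_u$ commutes with
$L_{X\setminus D}$ for $D=\supp(u)$. Hence it maps $V_S$ into $V_{S\cup D}$,
and it commutes with every $P^D_S$.

Let $\widetilde U_u$ act as $U_{\gamma_Su}$ on each label $S\supseteq D$, and
as $U_{u_0}$ on the other labels, for a fixed $u_0\in\Omega'$. Then
$\widetilde U_uJ_D=J_DU_u$, and all the leaves $\gamma_Su$ used here lie in
$\Omega'$. Put
\[
\widetilde{\mathcal U}
=\sum_u\proj u\otimes C_{\supp(u)}^*\,\widetilde U_u\,C_{\supp(u)} .
\]
The projections $\proj u$ are mutually orthogonal and preserve $\cH_0$. So
Step~1 gives
\begin{equation}
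\label{onequery}
\|\widetilde{\mathcal U}J_\emptyset\psi-J_\emptyset\,\mathcal U\psi\|
=O(d/\sqrt r)\,\|\psi\|
\qquad\text{whenever }\psi,\ \mathcal U\psi\in\cH_0 .
\end{equation}

\emph{Step 3: the whole run.} Run $A$ in $\cH$, with $\mathcal U$ as the query,
from the constant function $\phi_0$ whose value is the initial state of $A$.
After $t$ queries the state lies in $\sum_{|S|\leq dt}V_S\subseteq\cH_0$. If
$\phi$ is the final state and $M$ is the accepting projection, then
$\|M\phi\|^2=\EE_hA(x\circ h)$.

Run $A$ a second time, with $\widetilde{\mathcal U}$ as the query, from
$J_\emptyset\phi_0=\ket\emptyset\otimes\phi_0$. Let $\widetilde\phi$ be the
final vector. Operators on $\cA$ commute with $J_\emptyset$, so
\eqref{onequery} gives $\|\widetilde\phi-J_\emptyset\phi\|=O(dT/\sqrt r)$.
Applying Lemma~\ref{frame}(1) to $M\phi$, we conclude that
\[
\|M\widetilde\phi\|^2=\EE_hA(x\circ h)+O(\kappa/\sqrt r).
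\]

\emph{Step 4: the algorithm $A'$.} Every operator of the second run preserves
the decomposition of $\cH$ along the cosets $h_0H_\Delta$. Identify such a
coset with $H_\Delta$ through $h'\mapsto h_0h'$. The admissible operators then
depend neither on $h_0$ nor on $x$. The operator
$\sum_u\proj u\otimes\widetilde U_u$ becomes a single query to $x\circ h_0$, at
a position $h'\gamma_Su$ or $h'u_0$. This position lies in $\Omega'$, and it
can be computed reversibly from the registers holding $h'$, $S$ and $u$.

An operator of norm at most $1$ is a corner of a unitary acting on one more
qubit. Use a fresh qubit for each such operator, and reject at the end unless
all these qubits are $0$. This defines a $T$-query algorithm $A'$ that reads
only $\Omega'$ and satisfies
$\EE_{h_0\in H}A'(x\circ h_0)=\|M\widetilde\phi\|^2$.
\end{proof}

\begin{corollary}
\label{simulation}
Let $G$ have a $(b,d)$-tree, and let $T\geq1$ and $0<\varepsilon<1$. There is a
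set $B\subseteq E$ of size $O_{b,d}((T/\varepsilon)^{2d})$ with the following
property. For every $T$-query algorithm $A$ on $\Sigma^E$, there is a map
$\alpha\colon\Sigma^B\to[0,1]$ such that, for all $x$,
\[
\bigl|\EE_{g\in G}A(x\circ g)-\EE_{g\in G}\,\alpha\bigl((x\circ g)|_B\bigr)\bigr|
\leq\varepsilon .
\]
\end{corollary}

\begin{proof}
Using a section of $\theta$, view $A$ as an algorithm on words indexed by the
leaves, applied to $x\circ\theta$. Apply Theorem~\ref{reduction} for
$j=0,\dots,b-1$ in turn. The set of leaves that remains before step $j$ is
$G_j$-stable, since $G_j$ preserves the supports of smaller depth. A uniform
element $g$ of $G$ has the same law as $gh$ with $h\in G_j$. So each step
changes the average over $G$ by $O(\kappa/\sqrt r)$. The last algorithm reads
only $\Omega_r$. Take for $r$ a large enough multiple of
$\lceil T/\varepsilon\rceil^2$, put $B=\theta(\Omega_r)$, and use
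Proposition~\ref{window}.
\end{proof}

\section{Case of a class of infinite dimension}
\label{sec.infinite}

The case distinction in this section is that of~\cite{BCGKPW}, where
superpolynomial speedups are obtained. We need constructions that give
exponential speedups over $\{0,1\}$ in every case.

\begin{definition}
An \textbf{$(N,q)$-code} for $G$ is a family of words $x_y\in\{0,1\}^E$,
indexed by $y\in\{0,1\}^N$, with two properties. Each letter $x_y(e)$ depends
on at most one bit of $y$. A randomized algorithm, given $j$ and $q$ queries to
$x_y\circ g$, returns $y_j$ with probability at least $2/3$, for all $y$ and
all $g\in G$.
\end{definition}

\begin{proposition}
\label{codes}
If $\cG$ has infinite dimension, then groups of $\cG$ have
$(N,(\log N)^{O(1)})$-codes with $N$ arbitrarily large.
\end{proposition}

The primitive components are handled by a random construction.

\begin{lemma}
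\label{random}
Let $\cF$ be a set of at most $2^\mu$ injections from a set $I$ of size $n$ to
a finite set $J$, any two of which differ in at least $n/\mu$ points. Assume
that $n$ is large enough and that $1\leq\mu\leq n^{1/3}$, and put
$N=\lfloor\sqrt n\rfloor$. There are words $x_y\in\{0,1\}^J$, each letter
depending on at most one bit of $y\in\{0,1\}^N$, such that any $y_j$ can be
recovered with probability at least $5/6$ from $O(\mu^2)$ queries to
$x_y\circ\iota$, for an unknown $\iota\in\cF$.
\end{lemma}

\begin{proof}
Label the points of $J$ independently. Use the constants $0$ and $1$ with
probability $1/3$ each, and each variable $y_j$ with probability $1/(3N)$. This
defines the words $x_y$. The probability that some variable is missing from the
image of some $\iota$ is at most $2^\mu Ne^{-n/(3N)}$.

For $\iota\neq\iota'$, the pairs $\{\iota(u),\iota'(u)\}$ with
$\iota(u)\neq\iota'(u)$ form a multigraph of maximum degree at most $2$. So at
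least $n/(3\mu)$ of them are disjoint. Each of these receives the two different
constants with probability $2/9$, independently. By Chernoff's bound, at least
$n/(27\mu)$ of them do, except with probability $e^{-\Omega(n/\mu)}$. A union
bound yields a labeling for which none of these failures occurs.

To decode, query $O(\mu^2)$ random points of $I$, and discard each $\iota'$
that predicts a wrong constant at one of them. With probability at least $5/6$,
only $\iota$ remains. Then query a point that $\iota$ maps to the label $y_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{codes}]
First, a code for the $i$-th component of a chain gives a code for $G$. Indeed,
view its words as words on $B_{i-1}$ that are constant on the translates of
$B_i$. Copy them to each translate of $B_{i-1}$ by a fixed element of $G$, and
put $0$ outside the orbit. The restriction of $x_y\circ g$ to $B_{i-1}$ is then
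the original word, permuted by an element of the component.

By Definition~\ref{def.dimension}, one of the following four cases occurs.

\emph{Case 1: the number of orbits is unbounded.} Let $x_y$ equal $y_j$ on the
$j$-th orbit.

\emph{Case 2: there are components of unbounded degree that are not Cameron
groups.} In view of Theorem~\ref{maroti}, it suffices to treat a transitive
group $P$ of large degree $n$ with $\mu:=\log|P|\leq\log^6n$. Some set of at
most $\mu$ points has trivial pointwise stabilizer in $P$. It meets every
translate of the set of points moved by a given nontrivial element. By
transitivity, this element moves at least $n/\mu$ points. Apply
Lemma~\ref{random} with $\cF=P$.

\emph{Case 3: there are Cameron components $P$ of unbounded weight $w=pt$.} The
degree of $P$ is at least $2^w$. If $m\leq w^4$, then $\log|P|\leq w^6$ for
large $w$, and the argument of Case~2 applies. So assume that $m>w^4$.

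Let $I$ and $J$ be the sets of choices of $p$ symbols in each of $t$ rows, of
lengths $3p$ and $w^3$ respectively. Let $\cF$ consist of the maps $I\to J$
induced by the injections of symbols that send the $t$ rows into $t$ distinct
rows. Then $|I|\geq3^w$, and $|\cF|\leq t!\,w^{9w}\leq2^{w^2}$ for large $w$.
Suppose that two injections $\sigma,\sigma'$ differ at a symbol $a$. The
induced maps then differ at every element of $I$ that contains $a$ and omits
the symbol $\sigma'^{-1}\sigma(a)$, if the latter exists. These elements form a
proportion at least $2/9$ of $I$. So Lemma~\ref{random} applies with $\mu=w^2$
and gives words on $J$.

Color each row of $P$ with $w^3$ colors, as evenly as possible. A point of $P$
whose symbols have distinct colors within each row determines an element of
$J$; give it the letter of that element. Give the letter $0$ to the other
points. The decoder picks $3p$ distinct random symbols in each row, and only
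queries the resulting copy of $I$. With probability $1-O(1/w)$, the images of
these symbols under the unknown $g\in P$ have distinct colors within each row.
The decoder then sees the word on $J$ composed with some $\iota\in\cF$, and it
recovers $y_j$ as in Lemma~\ref{random}.

\emph{Case 4: the chains have unbounded length.} Let $a$ be large, put
$M=10(2a+4)$, and take a chain of length at least $a+2\lceil\log M\rceil$. The
translates of its blocks form a tree. At each node of depth less than $a$,
color the children with $0$ and $1$, using each color for at least a third of
them. Call the translates of $B_a$ \emph{cells}. The colors along its branch
give each cell an address $j\in\{0,1\}^a$, and we index the bits of $y$ by
these $N=2^a$ addresses.

A cell of address $j$ will store the word $v=(j,y_j)$ of length $a+1$. It
consists of at least $M$ translates of $B_{a+\lceil\log M\rceil}$, each of size
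at least $M$. Distribute the indices $1,\dots,a+1$ among these sub-blocks as
evenly as possible. In a sub-block of index $i$, put ones on a proportion of
the points within $1/M$ of $(2i+v_i)/(2a+4)$. Put zeros everywhere else.

Any $g\in G$ maps cells to cells and sub-blocks to sub-blocks. By sampling
sub-blocks of a cell and estimating their densities in $x_y\circ g$, we can
read the word stored in the image of that cell, with $a^{O(1)}$ queries and
error at most $2^{-a}$. To reach the address $j$, descend from the root. At
each node, try $a$ random children, and read one cell below each to learn the
color of its image. Move to a child whose image has the required color. This
finds $y_j$ with $a^{O(1)}$ queries and with error tending to $0$.
\end{proof}

\section{Proof of the main theorem}
\label{sec.proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $f$ be $G$-invariant, with $G\in\cG$. Take an algorithm for $f$ with error
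at most $1/10$ and $T=O(\Q(f))$ queries. Apply Proposition~\ref{trees} and
Corollary~\ref{simulation}, with $\varepsilon=1/10$. The classical algorithm
picks $g\in G$ at random, reads $x$ on $gB$, and accepts with probability
$\alpha((x\circ g)|_B)$. It errs with probability at most $1/5$, so
$\R(f)\leq|B|=O(\Q(f)^{2d})$.

We now show that the exponent is optimal. Fix $0<\delta<1$ and let $s$ be
large. Take a group and a branch as in the last claim of
Proposition~\ref{trees}, and keep only the translates of this branch. Color the
children of each wide node with $s$ colors, as evenly as possible. Each leaf
gets an address in $\{1,\dots,s\}^d$. Let $y$ be a word of $N=s^d$ bits,
indexed by the addresses. Let the letter $x_y(e)$ consist of $e$ itself and of
the list of the bits of $y$ at the addresses of the leaves in $\theta^{-1}(e)$.
The word $x_y\circ g$ determines $y$, so we may define a $G$-invariant function
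by
\[
f(x_y\circ g)=F_N(y),
\]
where $F_N$ is given by Theorem~\ref{forrelation}. Each letter depends on at
most $b$ bits of $y$. Hence $\R(f)\geq\R(F_N)/b=\Omega(s^{d(1-\delta)})$.

A query to $x_y\circ g$ at $e$ reveals $ge$. By Proposition~\ref{trees}(2), the
image $gv$ of any node $v$ can thus be computed with $b$ queries. To find
$y_j$, descend from the root. At a wide node, use Grover search to find a child
whose image has the color prescribed by $j$. At any other node, take any child.
On reaching a leaf $u$, query $\theta(u)$. This uses $O(\sqrt s)$ queries, so
$\Q(f)=O(\sqrt s)$. Therefore no exponent smaller than $2d(1-\delta)$ is valid,
and $\delta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Take an $(N,q)$-code from Proposition~\ref{codes}, and take $F_N$ with
$\delta=1/2$. The existence of the decoder shows that $x_y\circ g$ determines
$y$, so $f(x_y\circ g)=F_N(y)$ defines a $G$-invariant function. It satisfies
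$\R(f)\geq\R(F_N)=\Omega(\sqrt N)$. Replacing each query of the algorithm for
$F_N$ by an amplified, reversible run of the decoder gives
$\Q(f)=O(q)\leq(\log N)^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Suppose that $d$ is finite, and apply Proposition~\ref{window} with
$r=\max(6z,dk)$. Every orbit of $k$-subsets of $E$ has a member contained in
$\theta(\Omega_r)$. So $\varphi_G(k)\leq(b^br^d)^k\leq(2k)^{ck}$ for a suitable
constant $c$.

Conversely, assume such a bound. The number of orbits of any $G\in\cG$ on $E^k$
is then at most $(2k)^{c'k}$, for some constant $c'$. Taking $k=1$ bounds the
number of orbits. Taking $k=2$ bounds the lengths of the chains, because the
pairs $(e,e_i)$ with $B_\ell=\{e\}$ and $e_i\in B_{i-1}\setminus B_i$ lie in
distinct orbits.

Let $P$ be a component of large degree $n$. Choose a point in each of the
blocks that it permutes. If two $k$-tuples of these points lie in the same
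$G$-orbit, then the corresponding tuples of blocks lie in the same $P$-orbit.
Hence $n^k\leq|P|\,(2k)^{c'k}$. Taking $k=\lfloor n^{1/(2c')}/2\rfloor$ gives
$\log|P|\geq n^\delta$, for a constant $\delta>0$. By Theorem~\ref{maroti}, $P$
is a Cameron group. Then $\log|P|=O(m\log^2n)$ and $p\leq\log n$, so
$m/p\geq n^{\delta/2}$ for large $n$. Since $n=\binom mp^t\geq(m/p)^{pt}$, the
weight $pt$ is at most $2/\delta$. The dimension is therefore finite.
\end{proof}

\end{document}
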